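\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Qab}{{\mathbb Q}^{\rm ab}}
\newcommand{\Gdiv}{\Gamma_{\rm div}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\al}{\alpha}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}

\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\baselineskip=17pt

\begin{center}
{\bf A relative Dobrowolski bound over $p$-adic Lie extensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{7 mm}

{\bf 1. Introduction.}

Write $h$ for the absolute logarithmic Weil height. For a subgroup $\Gamma$ of $\Qbar^{*}$, put
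\[
\Gdiv=\{x\in\Qbar^{*}: x^{k}\in\Gamma \mbox{ for some } k\geq 1\}.
\]
When $\Gamma$ is trivial, this is the group of roots of unity. Given an infinite algebraic extension $L$ of $\bbQ$, the {\it relative Lehmer problem} over $L$ asks for a lower bound for $h(\al)$ in terms of
\[
D=[L(\al):L]
\]
alone. The best that can be hoped for is a constant times $1/D$.

The model is Lehmer's question \cite{Lehmer}, in which $L$ is replaced by $\bbQ$. In 1979, Dobrowolski \cite{Dob} answered it up to the factor $(\log\log D/\log D)^{3}$. The first infinite base field to be treated was $\Qab$. In 2000, Amoroso and Dvornicich \cite{ADv} showed that the positive heights of its elements stay away from zero. Amoroso and Zannier \cite{AZ} then obtained the bound $1/D$ over this field, up to the factor $(\log\log 5D/\log 2D)^{13}$. Amoroso and Delsinne \cite{ADe} lowered the power of $\log 2D$ to $4$, and in 2009 Delsinne \cite{Del} proved a version for several numbers.

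Two families of non-abelian fields have since received much attention. The first consists of the fields cut out by Galois representations. In 2013, Habegger \cite{Hab} found a height gap in the field generated by the torsion points of an elliptic curve over $\bbQ$. Gaps for other representations, under local hypotheses, are due to Amoroso and Terracini \cite{AT}, Conti and Terracini \cite{CT} and Piras \cite{Piras}. These results concern $D=1$. Recently Jha and Thangadurai \cite{JT}, starting from a theorem of OpenAI, obtained a gap for each fixed $D$ over finitely ramified, virtually nilpotent towers. Over fields of bounded root discriminant their bound has order $1/(D^{2}\log 2D)$.

The second family consists of radical extensions. Let $\Gamma$ have finite rank and take $L=\bbQ(\Gamma)$. A conjecture of R\'emond \cite[Conjecture 3.4]{Rem} predicts that $h(\al)\geq c/D$ for all $\al\notin\Gdiv$. Its {\it weak form} asks for $h(\al)\geq c(\epsilon)/D^{1+\epsilon}$. In 2016, Amoroso \cite{Am} proved the case $D=1$ for the group generated by all the $3$-power roots of $2$. Further results for $D=1$ were obtained by Plessis \cite{Ple} and by Conti, Del Corso, Plessis and Terracini \cite{CDPT}.

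Here we prove the bound $1/D$, up to a power of $\log D$, for the $p$-adic towers in both families. Let $K$ be a number field and $p$ a prime. Call a Galois extension $F/K$ {\it $p$-admissible} if
\begin{itemize}
\item $\Gal(F/K)$ is a $p$-adic Lie group, only finitely many primes of $K$ ramify in $F$, and $F$ contains the group $\mu_{p^{\infty}}$ of $p$-power roots of unity;
\item the Lie algebra of $\Gal(F/K)$ is spanned by the Lie algebras of the inertia groups of the primes of $F$ above $p$.
\end{itemize}
According to the unramified Fontaine--Mazur conjecture \cite{FM}, the second condition follows from the first. We shall verify it directly in our applications.

\vspace{3 mm}

{\bf Theorem.} {\it Let $S$ be a finite non-empty set of primes and, for each $p\in S$, let $L_{p}/K$ be $p$-admissible. Let $L$ be the compositum of $\Qab$ and the fields $L_{p}$.

{\rm (i)} There are a finitely generated group $\Gamma\subset L^{*}$ and constants $c,\kappa>0$ such that every $\al\in\Qbar^{*}\setminus\Gdiv$ satisfies
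\[
h(\al)\geq\frac{c}{D(\log 3D)^{\kappa}},\qquad D=[L(\al):L].
\]

{\rm (ii)} If the Lie algebras of the groups $\Gal(L_{p}/K)$ are reductive, we may take $\Gamma=\{1\}$ and $\kappa=3d+4$, where $d$ is the sum of their dimensions.

{\rm (iii)} If each $L_{p}$ is generated over $K$ by all the $p$-power roots of the elements of a finitely generated group $\Gamma_{0}\subset K^{*}$, we may take $\Gamma=\Gamma_{0}$.}

\vspace{3 mm}

The roots of a fixed number outside $\Gdiv$ show that the exponent of $D$ is best possible. The roots of the elements of $\Gamma_{0}$ show that $\Gamma$ cannot always be trivial.

Part (ii), together with Lemma~\ref{lem:adm} below, gives the following result.

\begin{corollary}
\label{cor:rep}
Let $\rho:\Gal(\Qbar/K)\rightarrow{\rm GL}_{2}(E)$ be a continuous, semisimple, finitely ramified representation over a finite extension $E$ of $\bbQ_{p}$. Suppose that some inertia group above $p$ has infinite image in ${\rm PGL}_{2}(E)$. Let $L$ be generated by the field cut out by $\rho$ and all roots of unity. Then there are $c,\kappa>0$ such that
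\[
h(\al)\geq cD^{-1}(\log 3D)^{-\kappa}
\]
for every non-zero $\al$ of degree $D$ over $L$ which is not a root of unity.
\end{corollary}

The condition on inertia holds when $\rho$ has two distinct Hodge--Tate weights. Thus the corollary applies, for every $p$, to every cuspidal eigenform of weight at least $2$. It also applies to every elliptic curve over a number field, with $\kappa=16$.

Part (iii) gives the weak form of R\'emond's conjecture in the multiplicative group whenever roots are extracted at finitely many primes. All roots of unity may be adjoined as well.

\begin{corollary}
\label{cor:remond}
Let $\Gamma\subset\Qbar^{*}$ be finitely generated and let $m\geq 2$. Let $L$ be generated over $\Qab$ by the $m^{k}$-th roots of the elements of $\Gamma$, for all $k$. Then there are $c,\kappa>0$ such that
\[
h(\gamma\al)\geq cD^{-1}(\log 3D)^{-\kappa}
\]
for every $\gamma\in\Gdiv$ and every $\al\in\Qbar^{*}\setminus\Gdiv$ of degree $D$ over $L$.
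\end{corollary}

For $\gamma\in L$ this follows from the theorem and Lemma~\ref{lem:adm}. For any other $\gamma\in\Gdiv$ there are $\gamma'\in L\cap\Gdiv$ with $h(\gamma/\gamma')$ arbitrarily small, and we pass to the limit.

We do not obtain R\'emond's conjecture in full: the logarithmic factor remains, and our constants depend on $S$, so that roots of all orders are not covered.

The proof compares the minimal polynomial of $\al$ over $L$ with its conjugates. We use Fermat's little theorem as in \cite{Dob}, and a Vandermonde determinant as in Cantor and Straus \cite{CS}. Congruences coming from inertia go back to \cite{ADv,AZ}, and the use of nearly central elements to \cite{Hab,ADZ}. Sen's theorem serves a similar purpose in \cite{CT,JT}, and \cite{JT} compares a block of conjugates with its image under an inertia element. To reach the exponent $1$, we use about $\log\log D$ layers of the tower at once. Each polynomial is then congruent to about $\log D$ others, although which others depends on the place. This is enough to absorb the loss in Hadamard's inequality. The remaining difficulty is that $\al$ may contain a radical factor lying far higher in the tower than the rest of it. Lemma~\ref{lem:radical} deals with this.

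Constants implied by $\ll$ and $\gg$ may depend on $K$, the fields $L_{p}$ and $\Gamma$, but on nothing else.

\vspace{3 mm}

{\bf 2. Preliminary Lemmas.}

We first check that the fields in the corollaries are admissible. The $p$-adic cyclotomic character is denoted by $\chi$, and its differential by $d\chi$.

\begin{lemma}
\label{lem:adm}
The following extensions of $K$ are $p$-admissible.

\noindent
{\rm (i)} The field cut out by $\rho\oplus\chi$, with $\rho$ as in Corollary~{\rm\ref{cor:rep}}. Its Lie algebra is reductive.

\noindent
{\rm (ii)} The field generated by all the $p$-power roots of the elements of a finitely generated group $\Gamma_{0}\subset K^{*}$.
\end{lemma}

\begin{proof}
Only the condition on inertia needs proof. Let $\fg$ be the Lie algebra of the Galois group and $\fn$ the span of the Lie algebras of the inertia groups above $p$. Since $\fn$ is stable under conjugation, it is an ideal.

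(i) The algebra $\fg$ is reductive because it has a faithful semisimple representation. Its derived algebra $\fs$ embeds in ${\mathfrak{sl}}_{2}(E)$. We claim that $\fs\subset\fn$, and we may suppose that $\fs\neq 0$. The centralizer of a non-scalar $2\times 2$ matrix is commutative. Hence $\fs$ is simple, and the centre of $\fg$ acts on $E^{2}$ by scalars. By hypothesis some $X\in\fn$ does not act by a scalar. Then $[X,\fs]$ is a non-zero subset of $\fn\cap\fs$, which proves the claim.

If $\fn\neq\fg$, there is therefore a non-zero Lie algebra homomorphism $\fg\rightarrow\bbQ_{p}$ which kills $\fn$. On a small open subgroup it integrates to a homomorphism with image isomorphic to $\bbZ_{p}$. This gives a $\bbZ_{p}$-extension of a number field which is unramified above $p$. A $\bbZ_{p}$-extension is unramified at all other places, so we contradict the finiteness of the class number.

(ii) By Kummer theory, the kernel $\fa$ of $d\chi$ is an abelian ideal on which each $X\in\fg$ acts by the scalar $d\chi(X)$. Inertia above $p$ has open image under $\chi$, so $\fn$ contains an $X$ with $d\chi(X)\neq 0$. Thus $\fa=[X,\fa]\subset\fn$, and $\fn=\fg$.
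\end{proof}

Our argument will end with a number of controlled degree over $\Qab$, multiplied by an element of $\Gdiv$. The next lemma treats such numbers. Reductions of this kind to Lehmer's problem in higher dimension appear in \cite{Rem}.

\begin{lemma}
\label{lem:abelian}
Let $\Gamma\subset\Qbar^{*}$ be finitely generated, of rank $r$. There is $\lambda\geq 1$, depending only on $r$ and equal to $4$ if $r=0$, such that
\[
h(\gamma\beta)\gg\Delta^{-1}(\log 3\Delta)^{-\lambda}
\]
whenever $\gamma\in\Gdiv$, $\beta\in\Qbar^{*}\setminus\Gdiv$ and $[\Qab(\beta):\Qab]\leq\Delta$.
\end{lemma}

\begin{proof}
For $r=0$ this is contained in the main theorem of \cite{ADe}. For $r\geq 1$ we use Th\'eor\`eme 1.6 of \cite{Del}: if $x_{0},\ldots,x_{r}$ are multiplicatively independent and generate an extension of $\Qab$ of degree $\delta$, then
\[
h(x_{0})\cdots h(x_{r})\geq c(r)\,\delta^{-1}(\log 3\delta)^{-\lambda(r)},
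\]
where $c(r)>0$ and $\lambda(r)\geq 1$.

Let $g_{1},\ldots,g_{r}$ be a basis of $\Gamma$ modulo torsion. For a positive integer $N$, choose $x_{i}$ with $x_{i}^{N}=g_{i}$. Modulo torsion, $\gamma$ is a product of rational powers of the $g_{i}$. On rounding the exponents, we find integers $k_{i}$ such that $x_{0}=\beta x_{1}^{k_{1}}\cdots x_{r}^{k_{r}}$ satisfies
\[
h(x_{0})\leq h(\gamma\beta)+\frac{h(g_{1})+\cdots+h(g_{r})}{N}.
\]
The numbers $x_{0},\ldots,x_{r}$ are multiplicatively independent. We have $\delta\ll N^{r}\Delta$ and $h(x_{i})=h(g_{i})/N$ for $i\geq 1$. Hence $h(x_{0})\gg\Delta^{-1}(\log 3N\Delta)^{-\lambda}$, uniformly in $N$. Take $N=\lceil C\Delta^{2}\rceil$ with a sufficiently large constant $C$.
\end{proof}

For a monic polynomial $Q=\prod(Y-z_{i})$, we write $Q^{[q]}=\prod(Y-z_{i}^{q})$. At a non-archimedean place, $\|Q\|$ is the largest absolute value of a coefficient of $Q$. By Gauss's lemma it equals $\prod\max(1,|z_{i}|)$. Absolute values above $p$ are normalized by $|p|=1/p$.

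\begin{lemma}
\label{lem:fermat}
Let $Q$ and $R$ be monic polynomials of the same degree. Suppose that $\|Q-R\|\leq\delta\|Q\|$ at a place above $p$, where $\delta<1$. If $q$ is a power of $p$ and $\delta^{q}\leq 1/p$, then
\[
\|Q^{[q]}-R^{[q]}\|\leq p^{-1}\|Q^{[q]}\|.
\]
\end{lemma}

\begin{proof}
Let $e_{i}$ be the elementary symmetric functions in $z_{1},\ldots,z_{D}$. By Fermat's little theorem,
\[
e_{i}(z_{1}^{q},\ldots,z_{D}^{q})=e_{i}^{q}+pF_{i}(e_{1},\ldots,e_{D}),
\]
where $F_{i}$ has integer coefficients. Its total degree is at most $q$, since the other two terms have degree at most $q$ in each $z_{j}$. We also have $x^{q}-y^{q}\equiv(x-y)^{q}\bmod p$ in $\bbZ[x,y]$. As $\|R\|=\|Q\|\geq 1$, each coefficient of $Q^{[q]}-R^{[q]}$ has absolute value at most $\max(\delta^{q},1/p)\|Q\|^{q}$. Finally, $\|Q\|^{q}=\|Q^{[q]}\|$.
\end{proof}

The following lemma turns such congruences into a lower bound for the height. It is important that the indices $j$ in it may vary with the place.

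\begin{lemma}
\label{lem:vander}
Let $Q_{1},\ldots,Q_{M}\in\Qbar[Y]$ be monic of degree $D$. Suppose that their $MD$ roots are distinct and have height at most $\eta$. Let $\fp$ be a prime of $K$ above $p$. Assume that, for each place of $\Qbar$ above $\fp$ and each $i$, there are at least $T$ indices $j\neq i$ with $\|Q_{i}-Q_{j}\|\leq p^{-1}\|Q_{i}\|$. Then
\[
\frac{T\log p}{[K:\bbQ]}\leq\log(MD)+2MD\eta.
\]
\end{lemma}

\begin{proof}
Put $N=MD$, let $z_{1},\ldots,z_{N}$ be the roots, and let $V=\prod_{a<b}(z_{b}-z_{a})\neq 0$ be their Vandermonde determinant. For each place $v$ of the field $F=K(z_{1},\ldots,z_{N})$, write
\[
|V|_{v}=C_{v}\prod_{a=1}^{N}\max(1,|z_{a}|_{v})^{N-1}.
\]
Hadamard's inequality gives $C_{v}\leq N^{N/2}$ at the archimedean places. At the others $C_{v}\leq 1$, since $|z_{a}-z_{b}|_{v}\leq\max(1,|z_{a}|_{v})\max(1,|z_{b}|_{v})$.

Let $v$ lie above $\fp$ and let $i,j$ be a pair as in the hypothesis. In the Sylvester determinant, subtract the rows belonging to $Q_{i}$ from those belonging to $Q_{j}$. This shows that
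\[
|{\rm Res}(Q_{i},Q_{j})|_{v}\leq p^{-D}\|Q_{i}\|_{v}^{D}\|Q_{j}\|_{v}^{D}.
\]
Up to sign, the resultant is the product of those factors of $V$ which join a root of $Q_{i}$ to a root of $Q_{j}$. There are at least $MT/2$ such unordered pairs, so $C_{v}\leq p^{-NT/2}$.

Give $v$ the weight $[F_{v}:\bbQ_{v}]/[F:\bbQ]$. The places above $\fp$ have total weight at least $1/[K:\bbQ]$, and the product formula yields
\[
0\leq\frac{N}{2}\log N+N(N-1)\eta-\frac{NT\log p}{2[K:\bbQ]}.
\]
Dividing by $N/2$ finishes the proof.
\end{proof}

We now turn to the fields of the theorem. Replacing $K$ by a finite extension $K'\subset L$, and each $L_{p}$ by $K'L_{p}$, changes neither $L$ nor the hypotheses. We use this freedom to simplify the Galois group.

We need some standard facts from \cite{DDMS}. A compact $p$-adic Lie group of dimension $d_{p}$ has an open uniform subgroup $G$. Such a group is torsion-free and pro-$p$, and the logarithm identifies it with a lattice $\cL$ in its Lie algebra. The sets
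\[
G_{n}=\{g^{p^{n}}:g\in G\}=\exp(p^{n}\cL)
\]
are uniform normal subgroups of index $p^{d_{p}n}$. Let $\mu'$ be the group of roots of unity whose order has no prime factor in $S$.

\begin{lemma}
\label{lem:normal}
After enlarging $K$, we may assume that
\begin{equation}
\label{eq:product}
\Gal(L/K)=\Gal(K(\mu')/K)\times\prod_{p\in S}\Gal(L_{p}/K)
\end{equation}
and that the following hold for each $p\in S$. The group $G=\Gal(L_{p}/K)$ is uniform, and $\chi\equiv 1\bmod p^{2}$ on $G$. There are an integer $b\geq 2$ and elements $\tau_{1},\ldots,\tau_{d_{p}}\in G$, each in the inertia group of some prime of $L$ above $p$, such that

\noindent
{\rm (i)} $[G,G_{n}]\subset G_{n+b}$ for all $n\geq 0$;

\noindent
{\rm (ii)} for $n\geq b$, the group generated by $G_{n}$ and the $\tau_{j}^{p^{n-b}}$ contains $G_{n-1}$.
\end{lemma}

\begin{proof}
A first enlargement makes each $\Gal(L_{p}/K)$ a pro-$p$ group. The compositum $L_{S}$ of the $L_{p}$ then has Galois group $\prod_{p}\Gal(L_{p}/K)$. Every closed subgroup of this product is the product of its projections.

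The field $K(\mu')$ is unramified above $S$. So the subgroup fixing $L_{S}\cap K(\mu')$ contains all inertia groups above $S$, and is open by admissibility. Choose open uniform subgroups $U_{p}\subset\Gal(L_{p}/K)$ whose product lies in it, with $\chi\equiv 1\bmod p^{2}$ on $U_{p}$. Replacing $K$ by the fixed field of $\prod U_{p}$ gives (\ref{eq:product}). By the remark on closed subgroups, an inertia group of $L/K$ above $p$ is the product of its projections to the factors $\Gal(L_{\ell}/K)$, $\ell\in S$.

By admissibility there are inertia elements $\tau_{j}\in G$ whose logarithms form a basis of the Lie algebra. Choose $b\geq 2$ with $p^{b-1}\cL\subset\sum_{j}\bbZ_{p}\log\tau_{j}$. This inclusion is preserved if we replace $G$ by $G_{a}$ and each $\tau_{j}$ by $\tau_{j}^{p^{a}}$. After that replacement, $[\cL,\cL]\subset p^{a}\cL$. If $a$ is large enough, the Campbell--Hausdorff formula gives (i), and shows that the logarithm induces group isomorphisms $G_{n-b}/G_{n}\cong p^{n-b}\cL/p^{n}\cL$ for all $n\geq b$. These give (ii).
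\end{proof}

From now on $K$ is chosen in this way. In the next three lemmas $p\in S$ is fixed, and $G=\Gal(L_{p}/K)$ is regarded as a subgroup of $\Gal(L/K)$ by means of (\ref{eq:product}). In particular, $G$ fixes every root of unity of order prime to $p$.

\begin{lemma}
\label{lem:sen}
There is a constant $0<c_{1}\leq 1$ with the following property. Let $w$ be a valuation of $L$ with $w(p)=1$, let $0\leq s\leq n$, and let $\tau\in G_{n-s}$ belong to the inertia group of $w$. Then every $x\in L^{*}$ fixed by $G_{n}$ satisfies
\[
w\left(\frac{\tau x}{x}-1\right)\geq c_{1}p^{-d_{p}s}.
\]
\end{lemma}

\begin{proof}
Up to conjugation there are finitely many $w$, so we fix one. Let $k$ be the completion of the maximal unramified extension of $K_{w}$, and let $e$ be its absolute ramification index. The group $I=\Gal(kL_{p}/k)$ is the intersection of $G$ with the inertia group of $w$. If $I$ is finite then it is trivial, and there is nothing to prove.

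Otherwise put $I_{n}=I\cap G_{n}$. For large $n$ this is $\exp(p^{n}(\cL\cap{\rm Lie}\,I))$, so these groups form a Lie filtration. Sen's theorem \cite{Sen} compares such a filtration with the ramification groups $I^{u}$ in the upper numbering: there is $c_{2}\geq 0$ such that
\[
I^{ne+c_{2}}\subset I_{n}\subset I^{ne-c_{2}}\qquad(n\geq 0),
\]
where $I^{u}=I$ for $u\leq 0$.

Let $k_{n}$ be the fixed field of $I_{n}$, let $\pi$ be a uniformizer of $k_{n}$, and put $\theta=w(\tau\pi/\pi-1)$. Note that $w(\pi)=1/(e[I:I_{n}])$. Fix an integer $a$ with $ae\geq 2c_{2}+1$ and write $m=n-s$. We claim that
\begin{equation}
\label{eq:theta}
\theta\geq e^{-1}p^{-d_{p}(s+a)}.
\end{equation}
If $m<a$, this follows from $\theta\geq w(\pi)$, which holds because $I$ is a pro-$p$ group. Suppose that $m\geq a$. Then $\tau\in I^{u}$ with $u=me-c_{2}\geq 1$, and $I^{y}\subset I_{m-a}$ for all $y\geq u-1$. Passing to the lower numbering of $I/I_{n}$ (see \cite[Chapter IV]{Serre}), we obtain
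\[
\frac{\theta}{w(\pi)}\geq\int_{0}^{u}[I:I^{y}I_{n}]\,dy\geq[I:I_{m-a}].
\]
Since $[I_{m-a}:I_{n}]\leq p^{d_{p}(s+a)}$, this proves (\ref{eq:theta}).

By (\ref{eq:product}), $x$ lies in a tamely ramified extension of $k_{n}$. Such an extension has the form $k_{n}(\varpi)$ with $\varpi^{f}=\pi$ and $p\nmid f$. Extend $\tau$ to an element of the absolute wild inertia group of $k$. Then $\tau\varpi/\varpi$ reduces to $1$ and its $f$-th power is $\tau\pi/\pi$, so $w(\tau\varpi/\varpi-1)=\theta$. Now $x$ is a power of $\varpi$ times a unit, and that unit is a polynomial in $\varpi$ over the integers of $k$. Hence $w(\tau x/x-1)\geq\theta$.
\end{proof}

Let $K_{n}\subset L_{p}$ be the fixed field of $G_{n}$, so that $K_{0}=K$. Define the group of radicals
\[
\cR_{n}=\{x\in L_{p}^{*}:x^{p^{a}}\in K_{n}\mbox{ for some }a\geq 0\}.
\]
The next lemma moves a radical down by $s$ layers, at a cost which depends on $s$ but not on $n$ or on the order of the radical.

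\begin{lemma}
\label{lem:radical}
Let $0\leq s\leq n$. Let $t\in L^{*}$ be such that $\sigma t/t$ is a root of unity for every $\sigma\in G_{n}$. Then there is $\gamma\in\cR_{n-s}$ such that $t^{p^{(d_{p}+1)s}}/\gamma$ is fixed by $G_{n}$.
\end{lemma}

\begin{proof}
Consider the continuous cocycle $\sigma\mapsto\sigma t/t$ on $G_{n}$. Its prime-to-$p$ part is a homomorphism on a pro-$p$ group, so is trivial. Its values therefore lie in $\mu_{p^{\infty}}\subset L_{p}$. By Hilbert's Theorem 90, some element of $L_{p}^{*}$ has the same cocycle, and this element lies in $\cR_{n}$. So we may assume that $t\in\cR_{n}$. By induction on $s$, it is enough to prove that, for $n\geq 1$,
\begin{equation}
\label{eq:onestep}
t^{p^{d_{p}+1}}\in\cR_{n-1}K_{n}^{*}\qquad\mbox{for all }t\in\cR_{n}.
\end{equation}

Write the group $A=\cR_{n}/\mu_{p^{\infty}}K_{n}^{*}$ additively. Its elements have $p$-power order, and $G/G_{n}$ acts on it. Fix $\sigma\in G_{n-1}$ and let $\partial=\sigma-1$. We claim that if $y\in A$ has order $p^{a}$, then $\partial y$ has order at most $\max(1,p^{a-2})$.

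Since $\mu_{p^{\infty}}$ is divisible, $y$ has a representative $x$ with $x^{p^{a}}\in K_{n}$. The cocycle $\xi(g)=gx/x$ on $G_{n}$ then takes values in $\mu_{p^{a}}$. For $g\in G_{n}$, Lemma~\ref{lem:normal}(i) lets us write $\sigma^{-1}g\sigma=gk^{p^{2}}$ with $k\in G_{n}$. The value at $g$ of the cocycle of $\sigma x/x$ is
\[
\frac{\sigma\xi(\sigma^{-1}g\sigma)}{\xi(g)}
=\xi(g)^{\chi(\sigma)-1}\cdot\sigma g\left(\xi(k)^{1+\chi(k)+\cdots+\chi(k)^{p^{2}-1}}\right).
\]
Both exponents are divisible by $p^{2}$, because $\chi\equiv 1\bmod p^{2}$. This proves the claim.

Now $\sigma^{p}\in G_{n}$, so $(1+\partial)^{p}=1$ on $A$. For any $y\in\partial A$ this gives
\[
py=-\sum_{i=2}^{p}\binom{p}{i}\partial^{\,i-1}y.
\]
If $y$ had order $p^{a}$ with $a\geq 2$, the left side would have order $p^{a-1}$ and the right side would have order at most $p^{a-2}$. Hence $p(\sigma-1)A=0$ for every $\sigma\in G_{n-1}$.

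Let $t_{1}$ be the product of the $\sigma t$, where $\sigma$ runs over the $p^{d_{p}}$ representatives of $G_{n-1}/G_{n}$. A suitable $p$-power of $t_{1}$ is a norm from $K_{n}$ to $K_{n-1}$, so $t_{1}\in\cR_{n-1}$. By what we have just shown, $t_{1}^{p}$ and $t^{p^{d_{p}+1}}$ have the same class in $A$. This is (\ref{eq:onestep}).
\end{proof}

It remains to identify the radicals at the bottom of the tower. In case (i) of the theorem, let $\Sigma$ be a finite set of places of $K$ containing the archimedean places and all those which ramify in some $L_{p}$. Take it so large that the ring of $\Sigma$-integers is principal, and let $\Gamma$ be the group of $\Sigma$-units. In cases (ii) and (iii), let $\Gamma$ be the group named there.

\begin{lemma}
\label{lem:bottom}
There is an integer $e\geq 1$ such that $\gamma^{e}\in K^{*}\Gdiv$ for all $\gamma\in\cR_{0}$.
\end{lemma}

\begin{proof}
Consider case (i), and take a prime of $K$ outside $\Sigma$. As a power of $\gamma$ lies in $K$, the order of $\gamma$ is the same at all primes of $L_{p}$ above it. This order is an integer, since the prime is unramified. After division by a suitable element of $K^{*}$, all these orders vanish, and we are left with an element of $\Gdiv$.

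For the other cases we use the argument of Sah's lemma. Let $F/K$ be Galois with $\mu_{p^{\infty}}\subset F$, and let $z$ be a central element of $\Gal(F/K)$ with $\chi(z)\neq 1$. Write $\chi(z)-1=eu$, where $e$ is a power of $p$ and $u\in\bbZ_{p}^{*}$. Suppose that $x\in F^{*}$ has a $p$-power in $K$, and put $\xi(\sigma)=\sigma x/x$. The identity $\xi(z\sigma)=\xi(\sigma z)$ reads
\[
\xi(\sigma)^{\chi(z)-1}=\sigma\xi(z)/\xi(z).
\]
Therefore $x^{e}/\xi(z)^{1/u}$ is fixed by every $\sigma$, and $x^{e}\in\mu_{p^{\infty}}K^{*}$.

In case (ii), $d\chi$ is non-zero and vanishes on the derived algebra, so it is non-zero on the centre of the Lie algebra. Exponentiating, we find a suitable $z$ for $F=L_{p}$.

In case (iii), let $F=K(\mu_{p^{\infty}})$. Kummer theory over $F$ gives $\gamma=\gamma_{1}x$, where $\gamma_{1}$ has a $p$-power in $\Gamma_{0}$ and $x\in F^{*}$. Then $x$ has a $p$-power in $K$, and the argument above applies because $F/K$ is abelian.
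\end{proof}

\vspace{3 mm}

{\bf 3. Proof of the Theorem.}

Let $\al\in\Qbar^{*}\setminus\Gdiv$ have degree $D$ over $L$. We begin with a familiar reduction. Choose $k\geq 1$ for which $D_{0}=[L(\al^{k}):L]$ is least, and put $\nu=D/D_{0}$. The norm of $\al$ from $L(\al)$ to $L(\al^{k})$ is $\al^{\nu}$ times a root of unity. Since $L$ contains all roots of unity, $\al^{\nu}\in L(\al^{k})$. So every positive power of $\al^{\nu}$ has degree $D_{0}$, and $D_{0}h(\al^{\nu})=Dh(\al)$. The bound for $\al^{\nu}$ implies the bound for $\al$. We may therefore assume that
\begin{equation}
\label{eq:stable}
[L(\al^{k}):L]=D\qquad\mbox{for all }k\geq 1.
\end{equation}
Put $\Lambda=\log 3D$.

Let $P=Y^{D}+a_{1}Y^{D-1}+\cdots+a_{D}$ be the minimal polynomial of $\al$ over $L$. Let $H$ be the set of $\sigma\in\Gal(L/K)$ for which there is a root of unity $\zeta$ with $\sigma a_{i}=\zeta^{i}a_{i}$ for all $i$. This is a subgroup, and it is open because it contains the stabilizer of $P$. The polynomials $\sigma P$ and $\zeta^{D}P(Y/\zeta)$ are irreducible over $L$, so they are equal as soon as they share a root. Consequently,
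\begin{equation}
\label{eq:cosets}
\begin{minipage}{0.8\textwidth}
if $\sigma H\neq\sigma'H$, then no root of $\sigma'P$ is a root of unity times a root of $\sigma P$.
\end{minipage}
\end{equation}

By (\ref{eq:stable}), $P$ is not a polynomial in $Y^{k}$ for any $k>1$. Hence the indices $i$ with $a_{i}\neq 0$ are coprime. Choose integers $m_{i}$, for these indices, with $\sum im_{i}=1$, and put
\[
t=\prod a_{i}^{m_{i}}\in L^{*}.
\]
For $\sigma\in H$ we have $\sigma t=\zeta t$, with $\zeta$ as above. So the coefficients $a_{i}/t^{i}$ of the minimal polynomial of $\al/t$ are fixed by $H$.

For each $p\in S$, let $n_{p}\geq 0$ be the least $n$ such that $H$ contains the subgroup $G_{n}$ of $G=\Gal(L_{p}/K)$. The main step is to show that
\begin{equation}
\label{eq:dichotomy}
\mbox{either}\qquad h(\al)\gg D^{-1}\Lambda^{-3d_{p}-1}\qquad\mbox{or}\qquad p^{n_{p}}\ll\Lambda.
\end{equation}

Fix $p$ and write $n=n_{p}$. With $b$ as in Lemma~\ref{lem:normal}, let $s\geq b$ be the least integer for which
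\begin{equation}
\label{eq:s}
\frac{p^{s-b}\log p}{[K:\bbQ]}\geq d_{p}s\log p+\log D+1.
\end{equation}
Then $p^{s}\ll\Lambda$. If $n<s$, the second alternative in (\ref{eq:dichotomy}) holds. So suppose that $n\geq s$.

We construct a family of polynomials for Lemma~\ref{lem:vander}. Put $q_{0}=p^{(d_{p}+1)s}$. By Lemma~\ref{lem:radical}, there is $\gamma\in\cR_{n-s}$ such that $t^{q_{0}}/\gamma$ is fixed by $G_{n}$. Since
\[
\al^{q_{0}}=\gamma\cdot(t^{q_{0}}/\gamma)\cdot(\al/t)^{q_{0}},
\]
we can write
\[
P^{[q_{0}]}=\sum_{i=0}^{D}\gamma^{i}B_{i}Y^{D-i},
\]
where $B_{0}=1$ and every $B_{i}\in L$ is fixed by $G_{n}$. For $\sigma\in G_{n-s}$, define
\[
R_{\sigma}=\sum_{i=0}^{D}\gamma^{i}\sigma(B_{i})Y^{D-i}.
\]
As $\sigma\gamma/\gamma$ is a root of unity, the roots of $R_{\sigma}$ are those of $\sigma P^{[q_{0}]}$ multiplied by a root of unity. Let $q_{1}$ be the least power of $p$ with $q_{1}\geq p^{d_{p}s}/c_{1}$, and put
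\[
Q_{\sigma}=R_{\sigma}^{[q_{1}]}.
\]

By (\ref{eq:stable}), each $Q_{\sigma}$ is irreducible over $L$. Two of these polynomials are therefore either equal or coprime. Let $M$ be the number of distinct ones. Since $Q_{\sigma}$ depends only on $\sigma G_{n}$, we have $M\leq p^{d_{p}s}$. Their $MD$ roots are distinct, and all have height
\[
\eta=q_{0}q_{1}h(\al)\ll p^{(2d_{p}+1)s}h(\al).
\]

Next we find the congruences. By the minimality of $n$, the group $H$ does not contain $G_{n-1}$. Lemma~\ref{lem:normal}(ii) then provides an index $j$ such that
\[
z=\tau_{j}^{p^{n-b}}\notin H.
\]
By Lemma~\ref{lem:normal}(i) and (\ref{eq:product}), $z$ is central in $\Gal(L/K)/G_{n}$. As $G_{n}\subset H$, no conjugate of $z$ lies in $H$. The element $\tau_{j}$ belongs to the inertia group of a prime of $L$ above $p$. Let $\fp$ be the prime of $K$ below it.

Take any place of $\Qbar$ above $\fp$, and let $w$ be its restriction to $L$. The inertia group of $w$ contains a conjugate $\tau\in G_{n-s}$ of $\tau_{j}^{p^{n-s}}$. Let $\sigma\in G_{n-s}$. Each $\sigma B_{i}$ is fixed by $G_{n}$, so Lemma~\ref{lem:sen}, applied to the non-zero coefficients, gives
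\[
\|R_{\tau^{a}\sigma}-R_{\sigma}\|\leq p^{-c_{1}p^{-d_{p}s}}\|R_{\sigma}\|
\]
for every integer $a$. By Lemma~\ref{lem:fermat} and the choice of $q_{1}$,
\[
\|Q_{\tau^{a}\sigma}-Q_{\sigma}\|\leq p^{-1}\|Q_{\sigma}\|.
\]

We claim that the polynomials $Q_{\tau^{a}\sigma}$ with $0\leq a\leq p^{s-b}$ are distinct. If two of them were equal, (\ref{eq:cosets}) would give $\sigma^{-1}\tau^{a}\sigma\in H$ for some $a$ with $0<a\leq p^{s-b}$. The order of $\tau$ modulo $G_{n}$ is a power of $p$, so it would follow that $\sigma^{-1}\tau^{p^{s-b}}\sigma\in H$. This is impossible, as that element is a conjugate of $z$.

Lemma~\ref{lem:vander} now applies with $T=p^{s-b}$. Comparing its conclusion with (\ref{eq:s}), we get
\[
1\leq 2MD\eta\ll p^{(3d_{p}+1)s}Dh(\al)\ll\Lambda^{3d_{p}+1}Dh(\al).
\]
This establishes (\ref{eq:dichotomy}).

Put $d=\sum_{p\in S}d_{p}$, and let $\lambda$ be the exponent attached to $\Gamma$ in Lemma~\ref{lem:abelian}. We shall prove the theorem with $\kappa=3d+\lambda$. If the first alternative in (\ref{eq:dichotomy}) holds for some $p$, there is nothing more to do. So assume that $p^{n_{p}}\ll\Lambda$ for every $p\in S$.

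Let $U\subset H$ be the product, over $p\in S$, of the subgroups $G_{n_{p}}$ of $\Gal(L_{p}/K)$, and let $F\subset L$ be its fixed field. By (\ref{eq:product}),
\[
[F:K(\mu')]=\prod_{p\in S}p^{d_{p}n_{p}}\ll\Lambda^{d}.
\]
Put $q_{p}=p^{(d_{p}+1)n_{p}}$ and $q=\prod_{p\in S}q_{p}$. Since each $d_{p}\geq 1$, we have $q\ll\Lambda^{2d}$.

Apply Lemma~\ref{lem:radical} at each $p$, this time with $s=n=n_{p}$. We obtain $\gamma_{p}\in L_{p}^{*}$, with a $p$-power in $K$, such that $t^{q_{p}}/\gamma_{p}$ is fixed by the $p$-component of $U$. The other components of $U$ fix $\gamma_{p}$. Hence, if $\gamma=\prod_{p}\gamma_{p}^{q/q_{p}}$, then $t^{q}/\gamma\in F$. The minimal polynomial of $\al/t$ over $L$ also has its coefficients in $F$. It follows that
\[
\beta=\frac{\al^{q}}{\gamma}=\frac{t^{q}}{\gamma}\left(\frac{\al}{t}\right)^{q}
\]
has degree at most $D$ over $F$.

By Lemma~\ref{lem:bottom}, there is an integer $e\geq 1$, independent of $\al$, such that $\gamma^{e}=x\gamma'$ with $x\in K^{*}$ and $\gamma'\in\Gdiv$. Thus
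\[
\al^{qe}=\gamma'\cdot x\beta^{e}.
\]
The number $x\beta^{e}$ is not in $\Gdiv$, because $\al$ is not. It lies in $F(\beta)$, so its degree over $\Qab$ is $\ll D\Lambda^{d}$. Lemma~\ref{lem:abelian} gives
\[
qe\,h(\al)=h(\gamma'x\beta^{e})\gg D^{-1}\Lambda^{-d-\lambda}.
\]
As $qe\ll\Lambda^{2d}$, we conclude that $h(\al)\gg D^{-1}\Lambda^{-3d-\lambda}$. In case (ii) the group $\Gamma$ is trivial and $\lambda=4$. All three parts of the theorem are proved.

\begin{thebibliography}{99}

\bibitem{Am} F. Amoroso, {\it On a conjecture of G. R\'emond}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 15 (2016), 599--608.

\bibitem{ADZ} F. Amoroso, S. David and U. Zannier, {\it On fields with Property (B)}, Proc. Amer. Math. Soc. 142 (2014), 1893--1910.

\bibitem{ADe} F. Amoroso and E. Delsinne, {\it Une minoration relative explicite pour la hauteur dans une extension d'une extension ab\'elienne}, in: Diophantine Geometry, CRM Series 4, Ed. Norm., Pisa, 2007, 1--24.

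\bibitem{ADv} F. Amoroso and R. Dvornicich, {\it A lower bound for the height in abelian extensions}, J. Number Theory 80 (2000), 260--272.

\bibitem{AT} F. Amoroso and L. Terracini, {\it Bogomolov property and Galois representations}, preprint, 2024.

\bibitem{AZ} F. Amoroso and U. Zannier, {\it A relative Dobrowolski lower bound over abelian extensions}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 29 (2000), 711--727.

\bibitem{CS} D. C. Cantor and E. G. Straus, {\it On a conjecture of D. H. Lehmer}, Acta Arith. 42 (1982), 97--100.

\bibitem{CDPT} A. Conti, I. Del Corso, A. Plessis and L. Terracini, {\it Small points in radical extensions of number fields}, arXiv:2607.29208.

\bibitem{CT} A. Conti and L. Terracini, {\it Bogomolov property for Galois representations with big local image}, preprint, 2025.

\bibitem{Del} E. Delsinne, {\it Le probl\`eme de Lehmer relatif en dimension sup\'erieure}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 42 (2009), 981--1028.

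\bibitem{DDMS} J. D. Dixon, M. P. F. du Sautoy, A. Mann and D. Segal, {\it Analytic Pro-$p$ Groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem{Dob} E. Dobrowolski, {\it On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979), 391--401.

\bibitem{FM} J.-M. Fontaine and B. Mazur, {\it Geometric Galois representations}, in: Elliptic Curves, Modular Forms, and Fermat's Last Theorem, Int. Press, 1995, 41--78.

\bibitem{Hab} P. Habegger, {\it Small height and infinite nonabelian extensions}, Duke Math. J. 162 (2013), 2027--2076.

\bibitem{JT} P. K. Jha and R. Thangadurai, {\it Heights in algebraic extensions of bounded root discriminant}, arXiv:2612.33963.

\bibitem{Lehmer} D. H. Lehmer, {\it Factorization of certain cyclotomic functions}, Ann. of Math. (2) 34 (1933), 461--479.

\bibitem{Piras} P. Piras, {\it Bogomolov property for modular Galois representations with nontrivial nebentypus}, arXiv:2603.13523.

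\bibitem{Ple} A. Plessis, {\it Minoration de la hauteur de Weil dans un compositum de corps de rayon}, J. Number Theory 205 (2019), 246--276.

\bibitem{Rem} G. R\'emond, {\it G\'en\'eralisations du probl\`eme de Lehmer et applications \`a la conjecture de Zilber--Pink}, in: Around the Zilber--Pink Conjecture, Panor. Synth\`eses 52, Soc. Math. France, 2017, 243--284.

\bibitem{Sen} S. Sen, {\it Ramification in $p$-adic Lie extensions}, Invent. Math. 17 (1972), 44--50.

\bibitem{Serre} J.-P. Serre, {\it Local Fields}, Grad. Texts in Math. 67, Springer, 1979.

\end{thebibliography}

\end{document}
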